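\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\one}{\mathbf{1}}

\title{\bf Density Classification on the Line by an Order Preserving
Cellular Automaton}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The density classification problem on $\Z$ asks for a two-state cellular
automaton which, started from independent cells of density $p$, converges to
all ones if $p>1/2$ and to all zeros if $p<1/2$. Solutions are known in higher
dimensions and on trees, while on the line correct convergence had been proved
only for $p$ near $0$ or $1$. In this paper we show that the modified traffic
rule classifies every density $p\ne1/2$, as conjectured by Bu\v si\'c, Fat\`es,
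Mairesse and Marcovici. Convergence is almost sure, with a stretched
exponential bound on the time at which a cell settles. The rule is not
monotone, but it turns out to preserve another order, which lets us follow the
strategy of the generic convergence theorems for monotone semiflows. We also
give applications to finite rings and to other groups.
\end{abstract}

\paragraph{Keywords:} density classification, cellular automata, monotone
dynamics, quasiconvergence, sharp threshold.

\section{Introduction}

One of the best known questions about cellular automata is whether cells that
see only their neighbors can find out which of two states is in the majority.
Let $X=\{0,1\}^\Z$ and let $\Phi:X\to X$ be a cellular automaton, that is, a
map which applies one local rule at all cells simultaneously. Write
$x^t=\Phi^t(x)$, and let $\PP_p$ be the measure under which the cells of $x$
are independent and equal to $1$ with probability $p$. Let $E$ consist of the
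uniform configurations $\zero,\one$ and the two checkerboards
$\cdots0101\cdots$. We consider the sets of densities
\[
\begin{array}{l}
Q=\{p\,|\,\mbox{every weak limit point of the law of $x^t$ is carried by $E$}\}\\
C_0=\{p\,|\,x^t\to\zero\ \ \PP_p\mbox{-almost surely}\}\\
C_1=\{p\,|\,x^t\to\one\ \ \PP_p\mbox{-almost surely}\}.
\end{array}
\]
The automaton \emph{classifies the density} if the law of $x^t$ tends weakly to
$\delta_\zero$ for all $p<1/2$ and to $\delta_\one$ for all $p>1/2$. This holds
in particular if $C_0=[0,1/2)$ and $C_1=(1/2,1]$.

Land and Belew \cite{LB} showed that no two-state automaton finds the majority
of every configuration on every finite ring. The version above was formulated
by Bu\v si\'c, Fat\`es, Mairesse and Marcovici \cite{BFMM}, who solved it on
$\Z^d$ for $d\ge2$ and on regular trees. They left open whether any local rule,
deterministic or random, solves it on $\Z$. On the basis of simulations they
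conjectured that three rules do: that of G\'acs, Kurdyumov and Levin
\cite{GKL}, the modified traffic rule studied by Kari and Le Gloannec
\cite{KL} (see also K\r urka \cite{Kurka}), and a random rule of Fat\`es
\cite{Fates}. Later, Taati \cite{Taati} proved for the first two that $C_0$
contains a neighborhood of $0$ and $C_1$ a neighborhood of $1$. To our
knowledge this is the strongest earlier result.

Taati's method requires the minority cells to form sparse islands, which the
rule erases one at a time. It does not reach densities near $1/2$. There it
would be natural to compare different densities by monotonicity, but the
candidate rules do not preserve the coordinatewise order of $X$.

In this paper we prove that $C_0=[0,1/2)$ and $C_1=(1/2,1]$ for the modified
traffic rule (Theorem~\ref{main}). This solves the problem on $\Z$, and proves
the conjecture of \cite{BFMM} for this rule. The starting point is that the
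rule preserves the order obtained by comparing the sums $x_i+x_{i+1}$ instead
of the cells themselves (Theorem~\ref{order}).

From there we follow the plan of Enciso, Hirsch and Smith \cite{EHS}, who build
on Hirsch \cite{Hirsch}. They restrict an order preserving semiflow to an
ordered line of initial data. A limit set dichotomy separates the limit sets of
different points, so that only countably many points of the line can behave
badly, and the unstable equilibria are then excluded by a second argument. Our
ordered line is the family $\PP_p$. Their dichotomy requires continuous time
and a strong form of order preservation, neither of which is available here. We
prove a substitute (Theorem~\ref{dichotomy}) from the sharp threshold theory of
Russo \cite{Russo}, Kahn, Kalai and Linial \cite{KKL} and Talagrand
\cite{Talagrand}. It uses the observation of Friedgut and Kalai \cite{FK} that
symmetry forces a sharp threshold. In our case the symmetry is an approximate
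shift invariance, produced by the coarsening of the dynamics. The checkerboards
play the part of the unstable equilibria. In the end the line has exactly one
exceptional point, $p=1/2$ (Theorem~\ref{arc}).

The last section shows that on a ring of $N$ cells the rule reaches the correct
consensus within $O(\log^4N)$ steps with high probability, and that the problem
is solvable on every countable group with an element of infinite order. We make
no claim about the other two candidates of \cite{BFMM}, or about rules in
continuous time.

\section{Definitions and Basic Results}

Intervals of cells are sets of integers, and $[S]$ equals $1$ if the statement
$S$ holds and $0$ otherwise. The \emph{traffic rule} $T$ replaces every word
$10$ by $01$:
\[
(Tx)_i=x_{i-1}(1-x_i)+x_ix_{i+1}.
\]
The \emph{filter} $K$ is given by
\[
(Kx)_i=\begin{cases}
0&\mbox{if }(x_{i-2},x_{i-1},x_i,x_{i+1})=(0,0,1,0),\\
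1&\mbox{if }(x_{i-1},x_i,x_{i+1},x_{i+2})=(1,0,1,1),\\
x_i&\mbox{otherwise.}
\end{cases}
\]
From now on $\Phi=K\circ T$ is the \emph{modified traffic rule}. The cell
$x^t_i$ depends only on the cells of $x$ in $[i-3t,i+3t]$. The rule fixes
$\zero$ and $\one$ and exchanges the two checkerboards. Both $T$ and $K$
commute with the involution $x\mapsto x^*$, where $x^*_i=1-x_{-i}$, and this
involution carries $\PP_p$ to $\PP_{1-p}$. We call it \emph{the symmetry}.

The \emph{charge} of $x$ at the site $i$ is
\[
c_i(x)=x_i+x_{i+1}-1\in\{-1,0,1\}.
\]
We write $c_i$ when $x$ is understood, and $c^t_i=c_i(x^t)$. A site is
\emph{positive}, \emph{negative} or \emph{uncharged} according to the sign of
its charge. Since $c_i(x^*)=-c_{-i-1}(x)$, the symmetry exchanges positive with
negative, and left with right.

A \emph{gap} is a pair $(a,b)$ of charged sites with $b-a\ge2$ and no charged
site between them. Its \emph{length} is $b-a$ and its \emph{type} is the pair
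of signs at $a$ and $b$. The cells $x_{a+1},\dots,x_b$ of a gap alternate. This
and the definition of charge give the following parity property.

\begin{description}
\item[(P)] Opposite charges are never adjacent. A gap has even length if its
two signs differ, and odd length if they agree.
\end{description}

An event $A\subset X$ is \emph{increasing} if $x\in A$ and $x_i\le y_i$ for all
$i$ imply $y\in A$. Let $A$ be increasing and depend on finitely many cells.
The \emph{influence} $I_i(A,p)$ is the $\PP_p$-probability that changing $x_i$
changes whether $x\in A$. Conditioning on the other cells gives
\begin{equation}\label{cov}
I_i(A,p)=\frac{\EE_p\big([x\in A]\,(x_i-p)\big)}{p(1-p)},\qquad 0<p<1.
\end{equation}
The next two theorems are the only nonelementary results that we quote. In
both, $\theta(p)=\PP_p(A)$ and $0<p<1$.

\begin{Theorem}[Russo's Formula \cite{Russo}]\label{russo}
$\theta'(p)=\sum_iI_i(A,p)$.
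\end{Theorem}

\begin{Theorem}[Talagrand {\cite[Corollary 1.2]{Talagrand}}]\label{tal}
There is a universal constant $\kappa\in(0,1]$ such that, if
$I_i(A,p)\le\eta$ for all $i$, then
\[
\theta'(p)\ge\kappa\,\theta(p)(1-\theta(p))\log(1/\eta).
\]
\end{Theorem}

The factor in \cite{Talagrand} is a constant multiple of the reciprocal of
$p(1-p)\log(2/(p(1-p)))$, and so is bounded below. We put $\gamma=\kappa/4$.

\section{$\Phi$ is Order Preserving}

Write $x\preceq y$ if $c_i(x)\le c_i(y)$ for all $i$. This is a partial order
once the two checkerboards are identified. If $x_i\le y_i$ for all $i$, then
$x\preceq y$.

For $k\ge0$, call the site $i$ \emph{$k$-positive} for $x$ if $i+k$ is positive
and no site of $[i-k,i+k]$ is negative. Call it \emph{$k$-negative} if $i-k$ is
negative and no site of $[i-k,i+k]$ is positive. The following lemma is
verified in the Appendix. Part (a) is the familiar description of traffic as
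ballistic annihilation; see \cite{BF}.

\begin{Lemma}\label{rule}
For every $x\in X$ and $i\in\Z$:
\begin{itemize}
\item[(a)] $c_i(Tx)=[c_{i+1}(x)=1]-[c_{i-1}(x)=-1]$.
\item[(b)] The site $i$ is positive for $Kx$ if and only if it is $k$-positive
for $x$ for some $k\in\{0,1,2\}$. It is negative for $Kx$ if and only if it is
$k$-negative for $x$ for some $k\in\{0,1,2\}$.
\end{itemize}
\end{Lemma}

\begin{Theorem}\label{order}
If $x\preceq y$, then $\Phi(x)\preceq\Phi(y)$. In particular, each $c^t_i$ is a
nondecreasing function of the initial cells.
\end{Theorem}

\begin{proof}
The expression in Lemma~\ref{rule}(a) is nondecreasing in the charges, so $T$
preserves $\preceq$. Let $x\preceq y$. A site which is $k$-positive for $x$ is
$k$-positive for $y$, and a site which is $k$-negative for $y$ is $k$-negative
for $x$. Hence $Kx\preceq Ky$ by Lemma~\ref{rule}(b).
\end{proof}

We record two more consequences of Lemma~\ref{rule}. The second, that finite
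islands are erased in linear time, is known \cite{KL}. The order gives a short
proof.

\begin{Lemma}\label{growth}
If $x$ has no negative site in $[i-3s,i+3s]$, then
\[
c^s_i=\max\{c_j(x)\,|\,i+s\le j\le i+3s\}.
\]
\end{Lemma}

\begin{proof}
Let $s=1$. By Lemma~\ref{rule}(a), $c_j(Tx)=c_{j+1}(x)\ge0$ for $|j-i|\le2$. By
Lemma~\ref{rule}(b), $c^1_i=\max(c_{i+1},c_{i+2},c_{i+3})$. The general case
follows by induction on $s$.
\end{proof}

\begin{Lemma}\label{erode}
If $x_i=1$ outside an interval of $\ell\ge1$ cells, then $x^{2\ell}=\one$.
\end{Lemma}

\begin{proof}
By Theorem~\ref{order} we may assume that $x_i=0$ exactly for $i\in[1,\ell]$.
By Lemma~\ref{rule} and induction, for $0\le s\le\ell-2$ the negative sites of
$x^s$ are those of $[1+s,\ell-1]$, and the positive ones are those outside
$[-s,\ell]$. The next application of $T$ removes the last negative charge. Thus
$x^{\ell-1}$ has no negative site and is positive outside $[1-\ell,\ell]$. This
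also holds if $\ell=1$. Every interval of $2\ell+1$ sites then contains a
positive site, so Lemma~\ref{growth} with $s=\ell$ gives $x^{2\ell-1}=\one$.
\end{proof}

\section{$Q$ Contains Every Density}

A site $b$ is a \emph{tail} if $b$ is negative and $b-1$ is not. By (P), the
site $b-1$ is then uncharged. We show in this section that tails become sparse,
whatever the initial configuration.

\begin{Lemma}\label{filter}
The filter $K$ keeps every nonzero charge in place. Moreover:
\begin{itemize}
\item[(a)] Every tail of $Kx$ is a tail of $x$.
\item[(b)] Every gap of $Kx$ of type $(+,-)$ is a gap of $x$ of that type.
\item[(c)] If $(a,b)$ is a gap of $x$ of type $(-,-)$, then $a+1$ and $a+2$ are
negative for $Kx$, and the sites strictly between $a+2$ and $b$ remain
uncharged.
\end{itemize}
\end{Lemma}

\begin{proof}
The first assertion is the case $k=0$ of Lemma~\ref{rule}(b).

(a) Let $b$ be a tail of $Kx$. If $b$ were $k$-negative for $x$ with
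$k\in\{1,2\}$, then $b-1$ would be $(k-1)$-negative for $x$, and hence negative
for $Kx$. So $b$ is negative for $x$. The site $b-1$ is not, since $K$ keeps
charges.

(b) The right end of the gap is a tail of $Kx$, so it is negative for $x$ by
(a). By the symmetry, the left end is positive for $x$. No site between them is
charged for $x$, since $K$ keeps charges.

(c) By (P), $b\ge a+3$ and $b+1$ is not positive. So $[a,a+4]$ has no positive
site, and $a+k$ is $k$-negative for $k=1,2$. A site $i$ with $a+2<i<b$ is not
$k$-negative for any $k\le2$, because $i-k$ is uncharged. Nor is it
$k$-positive: if $i+k$ is positive, then the negative site $b$ lies in
$[i,i+k]$.
\end{proof}

\begin{Lemma}\label{back}
If $b$ is a tail of $\Phi(x)$, then $b-1$ is a tail of $x$. Every gap of $x^t$
of type $(+,-)$ has length at least $2t+2$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{filter}(a), $b$ is a tail of $Tx$. Lemma~\ref{rule}(a) gives
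$c_{b-1}(x)=-1$. So $c_b(x)\ne1$, and $c_{b-1}(Tx)=-[c_{b-2}(x)=-1]$. Since
this is not $-1$, the site $b-1$ is a tail of $x$.

The second statement is clear for $t=0$. Let $(a,b)$ be a gap of $x^{t+1}$ of
type $(+,-)$. By Lemmas~\ref{filter}(b) and \ref{rule}(a), $c^t_{a+1}=1$ and
$c^t_{b-1}=-1$. Hence $a+1<b-1$, and $[a+1,b-1]$ contains a gap of $x^t$ of
type $(+,-)$. By induction, $b-a-2\ge2t+2$.
\end{proof}

\begin{Lemma}\label{tails}
Any two tails $b'<b$ of $x^t$ satisfy $b-b'\ge t+1$. Consequently, for all $p$,
\begin{equation}\label{taildensity}
\PP_p(0\mbox{ is a tail of }x^t)\le\frac1{t+1}.
\end{equation}
\end{Lemma}

\begin{proof}
By Lemma~\ref{back}, for $0\le s\le t$ the sites $b'-(t-s)$ and $b_s=b-(t-s)$
are tails of $x^s$. So $x^s$ has a gap $(a_s,b_s)$, and its length $\ell_s$ is
at most $b-b'$.

Suppose that this gap has type $(-,-)$ for some $s<t$. By (P), neither $a_s+2$
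nor $b_s+1$ is positive for $x^s$. By Lemma~\ref{filter}(a), $b_s+1$ is
negative for $Tx^s$. It follows from Lemma~\ref{rule}(a) that $(a_s+1,b_s+1)$
is a gap of $Tx^s$ of type $(-,-)$. By Lemma~\ref{filter}(c), the filter moves
its left end two steps to the right. The gap does not close, since $b_{s+1}$ is
a tail of $x^{s+1}$. Thus $(a_{s+1},b_{s+1})$ again has type $(-,-)$, and
$\ell_{s+1}=\ell_s-2$.

Now take $s=\lfloor t/2\rfloor$. If $(a_s,b_s)$ has type $(+,-)$, then
$\ell_s\ge2s+2\ge t+1$ by Lemma~\ref{back}. Otherwise the preceding paragraph
gives $\ell_s=\ell_t+2(t-s)\ge t+1$. This proves the first statement. At most
one of any $t+1$ consecutive sites is therefore a tail, and
(\ref{taildensity}) follows by shift invariance.
\end{proof}

\begin{Theorem}\label{quasi}
For all $p$ and $t$ we have $\PP_p(c^t_0\ne c^t_1)\le4/(t+1)$. In particular,
$Q=[0,1]$.
\end{Theorem}

\begin{proof}
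By shift invariance, the events $\{c^t_0=-1\ne c^t_1\}$ and
$\{c^t_0\ne-1=c^t_1\}$ have the same probability. It is at most $1/(t+1)$ by
(\ref{taildensity}). The symmetry gives the same bounds for positive charges,
and the inequality follows. Hence every weak limit is carried by the
configurations of constant charge. These are exactly the elements of $E$.
\end{proof}

See K\r urka \cite{Kurka} for earlier qualitative results of this kind, proved
with Lyapunov functions on the space of measures.

\section{The Limits at Different Densities are Ordered}

Theorem~\ref{quasi} still allows a limit to be a mixture of several elements of
$E$. We now compare the limits at two densities. For an event $A$, let
$\sigma A$ be its translate by one cell to the right.

\begin{Lemma}\label{threshold}
Let $1/4\le p<q\le3/4$ and $0<\varepsilon\le1$. Let $A$ be an increasing event
which depends on finitely many cells, and suppose that
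$\PP_r(A\triangle\sigma A)\le\varepsilon$ for all $r\in[p,q]$. Then
\[
\PP_p(A)\,\big(1-\PP_q(A)\big)\le\varepsilon^{\gamma(q-p)}.
\]
\end{Lemma}

\begin{proof}
We may assume that $A\ne\emptyset,X$. Fix $r\in[p,q]$, and write
$\theta=\PP_r(A)$, $I_i=I_i(A,r)$ and $\eta=\max_iI_i$. Since
$I_i=I_{i+1}(\sigma A,r)$, formula (\ref{cov}) gives
\[
|I_i-I_{i+1}|\le\frac{\varepsilon\max(r,1-r)}{r(1-r)}\le4\varepsilon.
\]
So if $I_j=\eta$, then $I_{j+k}\ge\eta/2$ for all integers
$0\le k\le\eta/(8\varepsilon)$. By Theorem~\ref{russo},
$\theta'\ge\eta^2/(16\varepsilon)$.

We claim that
\begin{equation}\label{diffineq}
\theta'\ge\gamma\,\theta(1-\theta)\log(1/\varepsilon).
\end{equation}
If $\eta\le\varepsilon^{1/4}$, this is Theorem~\ref{tal}. Otherwise
\[
\theta'\ge\frac{\varepsilon^{-1/2}}{16}\ge\frac{\log(1/\varepsilon)}{16}
\ge\frac14\,\theta(1-\theta)\log(1/\varepsilon),
\]
which again gives (\ref{diffineq}). Hence $\log(\theta/(1-\theta))$ increases
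by at least $\gamma(q-p)\log(1/\varepsilon)$ between $p$ and $q$. That is,
\[
\PP_p(A)(1-\PP_q(A))\le\varepsilon^{\gamma(q-p)}\,\PP_q(A)(1-\PP_p(A)),
\]
and the lemma follows.
\end{proof}

Let $A_{t,n}$ be the event that $x^t$ has no negative site in $[0,n]$.

\begin{Theorem}[Limit Set Dichotomy]\label{dichotomy}
If $1/4\le p<q\le3/4$, $t\ge1$ and $n\ge0$, then
\[
\PP_p(A_{t,n})\,\big(1-\PP_q(A_{t,n})\big)\le
\Big(\frac2{t+1}\Big)^{\gamma(q-p)}.
\]
\end{Theorem}

\begin{proof}
The event $A=A_{t,n}$ depends on finitely many cells, and it is increasing by
Theorem~\ref{order}. On $A\setminus\sigma A$ the site $n+1$ is a tail of $x^t$.
Since $\PP_r(A)=\PP_r(\sigma A)$, inequality (\ref{taildensity}) gives
\[
\PP_r(A\triangle\sigma A)=2\,\PP_r(A\setminus\sigma A)\le\frac2{t+1}
\]
for every $r$. Now apply Lemma~\ref{threshold}.
\end{proof}

To explain the name, let $\nu_p$ and $\nu_q$ be limits of the laws of $x^t$
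along a common sequence of times. By the case $n=0$, if $\nu_q(\{\zero\})>0$
then $\nu_p=\delta_\zero$. By the symmetry, if $\nu_p(\{\one\})>0$ then
$\nu_q=\delta_\one$. Thus $y\preceq z$ for every $y$ in the support of $\nu_p$
and every $z$ in the support of $\nu_q$. Comparison with the symmetric density
$1/2$ now eliminates the minority state.

\begin{Corollary}\label{minority}
Let $1/2<p\le3/4$ and $t\ge1$. The $\PP_p$-probability that $x^t$ has a
negative site in a given interval of $t$ sites is at most
$16\,(2/(t+1))^{\gamma(p-1/2)}$.
\end{Corollary}

\begin{proof}
Let $n=\lfloor t/4\rfloor$. By the symmetry and shift invariance,
$\PP_{1/2}(c^t_0=-1)=\PP_{1/2}(c^t_0=1)$, so both are at most $1/2$. If
$A_{t,n}$ fails, then either $0$ is negative or $[1,n]$ contains a tail. Hence
\[
\PP_{1/2}(A_{t,n})\ge\frac12-\frac n{t+1}\ge\frac14.
\]
Theorem~\ref{dichotomy}, applied to the densities $1/2$ and $p$, gives
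$1-\PP_p(A_{t,n})\le4\,(2/(t+1))^{\gamma(p-1/2)}$. Four translates of $[0,n]$
cover the given interval.
\end{proof}

\section{$C_1$ Contains Every Density above $1/2$}

It remains to exclude the checkerboards. By Lemma~\ref{growth} they are
unstable, since a single charge spreads through them at a linear rate. The next
lemma shows that charges are always available.

\begin{Lemma}\label{checker}
Let $t,m\ge1$. For every $p$, the $\PP_p$-probability that $x^t$ has no charged
site in a given interval of $15mt$ sites is at most $2^{-m}$.
\end{Lemma}

\begin{proof}
Let $F$ be the event that $x^t$ has no charged site in $[0,6t+1]$. On $F$ the
cells $x^t_0,\dots,x^t_{6t+2}$ alternate, so that
\[
F\subset\{x^t_{6t+1}\ne x^t_0\}\cap\{x^t_{6t+2}=x^t_0\}.
\]
Each of the cells $x^t_{6t+1}$ and $x^t_{6t+2}$ is independent of $x^t_0$, and
the two have the same law. The probabilities of the two events on the right
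therefore add up to $1$, and $\PP_p(F)\le1/2$.

The event $F$ depends on $12t+3\le15t$ consecutive initial cells. So its
translates by $0,15t,\dots,15(m-1)t$ are independent. All of them occur if
$[0,15mt)$ has no charged site.
\end{proof}

For $t\ge1$ define
\[
\rho_p(t)=\PP_p\big(x^t_i=0\mbox{ for some }i\in[0,t)\big).
\]

\begin{Lemma}\label{seed}
There is a universal constant $M$ such that for every $p>1/2$ there is a time
$t_0\le\exp(M/(p-1/2))$ with $\rho_p(t_0)\le2^{-14}$.
\end{Lemma}

\begin{proof}
First let $p\le3/4$. Put
\[
t=\big\lceil2^{\,1+30/(\gamma(p-1/2))}\big\rceil,\qquad s=240t,\qquad t_0=t+s.
\]
Let $G$ be the event that $x^t$ has no negative site in $[-3s,5s)$, and has a
charged site in each of $[2s,3s)$ and $[3s,4s)$. By Corollary~\ref{minority}
and Lemma~\ref{checker} with $m=16$,
\[
1-\PP_p(G)\le1920\cdot16\cdot2^{-30}+2\cdot2^{-16}\le2^{-14}.
\]
Suppose that $G$ occurs, and let $0\le i<2s$. Then $[i-3s,i+3s]$ has no
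negative site of $x^t$. The interval $[i+s,i+3s]$ contains $[2s,3s)$ or
$[3s,4s)$, and so has a positive site. By Lemma~\ref{growth}, $c_i^{t_0}=1$,
and in particular $x_i^{t_0}=1$. As $t_0\le2s$, we get
$\rho_p(t_0)\le2^{-14}$. The bound on $t_0$ is clear from its definition.

The event in the definition of $\rho_p(t_0)$ fails exactly when all sites of
$[0,t_0-2]$ are positive at time $t_0$. So for fixed $t_0$ its probability is
nonincreasing in $p$, by Theorem~\ref{order}. For $p>3/4$ we may therefore use
the time chosen for $3/4$, after doubling $M$.
\end{proof}

The next step is a standard renormalization. It is a variant of the sparseness
argument of G\'acs \cite{Gacs} used in \cite{Taati}.

\begin{Lemma}\label{recursion}
For all $p$ and $t\ge1$, we have $\rho_p(15t)\le5000\,\rho_p(t)^2$.
\end{Lemma}

\begin{proof}
The cells of $x^{15t}$ in $[0,15t)$ are determined by those of $x^t$ in
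$J=[-42t,57t)$. Divide $J$ into the $99$ blocks $[jt,(j+1)t)$, and call a block
bad if $x^t$ has a zero in it. The $j$th block is bad with probability
$\rho_p(t)$, and this event depends on the initial cells in $[(j-3)t,(j+4)t)$.
Hence the probability that there are two bad blocks whose indices differ by at
least $7$ is at most $\binom{99}2\rho_p(t)^2\le5000\,\rho_p(t)^2$.

If there are no two such blocks, the zeros of $x^t$ in $J$ lie in an interval
of $7t$ cells. Replace $x^t$ by $1$ outside $J$. By Lemma~\ref{erode}, the
resulting configuration becomes $\one$ in $14t$ steps. So $x^{15t}_i=1$ for all
$i\in[0,15t)$.
\end{proof}

For $p\ne1/2$, let $L_p=\exp(M/|p-1/2|)$, and let $e_p=[p>1/2]$ be the majority
state.

\begin{Theorem}\label{main}
For every $p\ne1/2$, $i\in\Z$ and $t\ge L_p$,
\begin{equation}\label{rate}
\PP_p\big(x^s_i\ne e_p\mbox{ for some }s\ge t\big)\le
\exp\Big(-\tfrac12\,(t/L_p)^{1/4}\Big).
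\end{equation}
Consequently $C_0=[0,1/2)$ and $C_1=(1/2,1]$, and the modified traffic rule
classifies the density on $\Z$.
\end{Theorem}

\begin{proof}
By the symmetry and shift invariance we may take $p>1/2$ and $i=0$. Let
$t_0\le L_p$ be given by Lemma~\ref{seed}, and put $t_k=15^kt_0$. Since
$5000\cdot2^{-14}\le\exp(-1)$, Lemma~\ref{recursion} and induction give
\[
5000\,\rho_p(t_k)\le\exp(-2^k).
\]
If $x^s_0=0$ for some $s\in[t_k,t_{k+1})$, then $x^{t_k}$ has a zero in
$[-42t_k,42t_k)$. This has probability at most $84\rho_p(t_k)$. Choose $j$ with
$t_j\le t<t_{j+1}$. The left side of (\ref{rate}) is at most
\[
\frac{84}{5000}\sum_{k\ge j}\exp(-2^k)\le\exp(-2^j).
\]
As $2^{j+1}\ge15^{(j+1)/4}\ge(t/L_p)^{1/4}$, this proves (\ref{rate}).

Letting $t\to\infty$, we see that almost surely every cell eventually equals
$e_p$. Finally, the symmetry shows that $1/2$ lies in neither $C_0$ nor $C_1$.
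\end{proof}

Our next result is the counterpart of Hirsch's theorem \cite{Hirsch} that an
ordered arc contains only countably many points which are not quasiconvergent.
Let $U_i$, $i\in\Z$, be independent and uniform on $(0,1)$. The configurations
$x(p)_i=[U_i\le p]$, $0\le p\le1$, form a totally ordered family, and $x(p)$
has law $\PP_p$.

\begin{Theorem}\label{arc}
Almost surely, the orbit of $x(p)$ converges to $\zero$ for all $p<1/2$ and to
$\one$ for all $p>1/2$, while in the orbit of $x(1/2)$ every cell changes
infinitely often.
\end{Theorem}

\begin{proof}
By Theorem~\ref{main}, the convergence statement holds almost surely for all
rational $p\ne1/2$. It extends to the other values by Theorem~\ref{order}.

Suppose that under $\PP_{1/2}$ the cell $0$ is eventually constant with
positive probability. By the symmetry, each of the two final values then has
positive probability. By ergodicity of the shift, both final values almost
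surely occur at some cells. So there are fixed $i,j$ and $s$ such that, with
positive probability, $x^t_i=0$ and $x^t_j=1$ for all $t\ge s$.

Let $J$ be a finite interval containing $j$ and $[i-3,i+3]$. On the event just
described, $x^t$ is not constant on $J$ for any $t\ge s$. Nor does it alternate
on $J$, since otherwise $x^{t+1}_i\ne x^t_i$. But by Theorem~\ref{quasi}, the
probability that $x^t$ is constant or alternating on $J$ tends to $1$, a
contradiction.
\end{proof}

\section{Finite Rings and Other Groups}

The rule $\Phi$ also acts on the ring $\Z/N\Z$, the original setting of the
problem. Although perfect classification is impossible there \cite{LB}, errors
are rare at every density other than $1/2$.

\begin{Theorem}\label{ring}
Let $p\ne1/2$, $N\ge2$ and $t=\lceil L_p(4\log N)^4\rceil$, and suppose that
$6t<N$. Start $\Phi$ on $\Z/N\Z$ from independent cells of density $p$. Then,
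with probability at least $1-1/N$, all cells equal $e_p$ from time $t$ on.
\end{Theorem}

\begin{proof}
The cell $x^t_i$ depends on $6t+1\le N$ initial cells, so it has the same law
as on $\Z$. By (\ref{rate}), it differs from $e_p$ with probability at most
$N^{-2}$. Sum over $i$, and recall that uniform configurations are fixed.
\end{proof}

The density may depend on $N$. If $|p-1/2|\ge2M/\log N$, then $L_p\le\sqrt N$,
and the hypothesis $6t<N$ holds for all large $N$.

The classification problem makes sense on any countable group $\Gamma$; see
\cite{BFMM}. A cellular automaton is then a map of $\{0,1\}^\Gamma$ which is
given by a local rule and commutes with left translations.

\begin{Corollary}
If $\Gamma$ has an element of infinite order, then some two-state cellular
automaton on $\Gamma$ classifies the density, with almost sure convergence.
\end{Corollary}

\begin{proof}
Let $g$ have infinite order. Define the new state at $h\in\Gamma$ by applying
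the local rule of $\Phi$ to the cells $hg^{-3},\dots,hg^3$. This commutes with
left translations, and it runs a copy of $\Phi$ on each coset
$\{hg^i\,|\,i\in\Z\}$. Theorem~\ref{main} applies to each of the countably many
cosets.
\end{proof}

\section{Appendix: The Rule in Terms of Charges}

We prove Lemma~\ref{rule}. For part (a), the definition of $T$ gives
\[
(Tx)_i+(Tx)_{i+1}-1=x_{i+1}x_{i+2}-(1-x_{i-1})(1-x_i).
\]
The two products on the right are $[c_{i+1}=1]$ and $[c_{i-1}=-1]$.

For part (b), it is enough by the symmetry to prove the statement about
positive sites. Observe that $K$ can change a cell only if that cell differs
from both of its neighbors. We consider the four values of $(x_i,x_{i+1})$.

\begin{itemize}
\item $(1,1)$. Neither cell changes, so $i$ is positive for $Kx$. It is also
$0$-positive for $x$.

\item $(0,0)$. Neither cell changes, so $i$ is not positive for $Kx$. As
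$c_i=-1$, it is not $k$-positive for any $k$.

\item $(0,1)$. The cell $i$ becomes $1$ exactly when $x_{i-1}=x_{i+2}=1$, and
in that case the cell $i+1$ does not change. So $i$ is positive for $Kx$ if and
only if $c_{i-1}\ge0$ and $c_{i+1}=1$, that is, if and only if it is
$1$-positive. It is not $0$-positive. If it is $2$-positive, then $c_{i-1}\ge0$
and $x_{i+2}=1$, so it is $1$-positive as well.

\item $(1,0)$. The cell $i+1$ becomes $1$ exactly when $x_{i+2}=x_{i+3}=1$. The
cell $i$ remains $1$ exactly when $(x_{i-2},x_{i-1})\ne(0,0)$. So $i$ is
positive for $Kx$ if and only if $c_{i+2}=1$ and $c_{i-2}\ge0$. In that case
$c_{i-1}\ge0$ and $c_i=c_{i+1}=0$, so this condition says that $i$ is
$2$-positive. Since $x_{i+1}=0$, it is neither $0$-positive nor $1$-positive.
\end{itemize}
This completes the proof. \qed

\end{document}
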